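\documentclass[11pt,reqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lm}{Lemma}
\newtheorem*{mtm}{Main Theorem}
\newtheorem*{ctm}{Centrality Theorem}
\newtheorem{mcl}{Corollary}
\theoremstyle{definition}
\newtheorem*{df}{Definition}
\theoremstyle{remark}
\newtheorem*{rk}{Remark}

\newcommand{\St}{\mathrm{St}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\C}{\mathrm{C}}
\newcommand{\Kt}{\mathrm{K}_2}
\newcommand{\ad}{\mathop{\mathrm{ad}}\nolimits}
\newcommand{\hgt}{\mathop{\mathrm{ht}}\nolimits}
\newcommand{\inv}{^{-1}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\renewcommand{\labelenumi}{\theenumi{\rm)}}
\renewcommand{\theenumi}{\alph{enumi}}

\title{Normal subgroups\\ of Kac--Moody Steinberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the normal structure problem for Kac--Moody groups whose Dynkin diagram is simply laced, of indefinite type and has no triangles, such as $\mathsf E_{10}$ and $\mathsf E_{11}$. Over an arbitrary commutative ring, every normal subgroup of the Steinberg group lies between the elementary and the full congruence subgroup of a unique level. For groups over domains, triangles may be allowed. This gives an analogue of Margulis' normal subgroup theorem for $\mathsf E_{10}(\ZZ)$.

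Our method resembles that by which van der Kallen and Lavrenov proved centrality of $\Kt$, and uses root elements of large height as generators. The same argument shows that the Kac--Moody $\Kt$ is central modulo its two unipotent parts. We also show that it need not be central.
\end{abstract}

\section*{Introduction}

In this paper we obtain the standard description of normal subgroups for simply laced Kac--Moody groups of indefinite type over commutative rings. The groups $\mathsf E_n(\ZZ)$, $n\geq10$, are among those covered.

For Chevalley groups such a description is classical. It goes back to Bass~\cite{Bass}. Over arbitrary commutative rings it is due to Wilson~\cite{Wil} and Golubchik~\cite{Gol} in the linear case, and to Vaserstein~\cite{Vas} and Abe~\cite{Abe} for the other types. Over $\ZZ$ it yields a special case of Margulis' normal subgroup theorem~\cite{Mar}. Untwisted affine Kac--Moody groups are closely related to Chevalley groups over Laurent polynomial rings, so the same theory applies to them.

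In indefinite type no such model exists. Caprace and R\'emy~\cite{CR} proved simplicity over sufficiently large finite fields by viewing the groups as lattices, and Marquis~\cite{M1} proved abstract simplicity of locally compact Kac--Moody groups. Over more general rings, the work so far concerns presentations~\cite{All,AC,MM,Cor}, integrality~\cite{ACLM} and rigidity~\cite{FHK}. We know of no description of normal subgroups in indefinite type over a ring which is not a field, even for $\mathsf E_{10}(\ZZ)$.

Our method resembles the proofs of centrality of $\Kt$ by van der Kallen~\cite{vdK} and Lavrenov~\cite{Lav}. There one exhibits a generating family of long root elements whose conjugates can be controlled inside the Steinberg group itself. Whenever the Steinberg relations say nothing about a root element, one rewrites it as a commutator; see also~\cite{Sus,SV}. We apply a similar scheme to an arbitrary normal subgroup in place of $\Kt$. The generating family now consists of root elements of very large positive or negative height, whose conjugates by a fixed element remain unipotent. The second ingredient is an affine subdiagram. Commutation with a root element far out along its null root erases all letters outside this subdiagram. What is left comes from the Steinberg group of a finite root system over $R[t,t\inv]$, where the known centrality theorems apply.

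Let $\Gamma$ be a connected simply laced Dynkin diagram of indefinite type. Denote by $\St(R)$ its Steinberg group over a commutative ring $R$, and by $U^\pm$ the subgroups generated by the positive and the negative root elements. Let $Z^\pm$ be the largest normal subgroup of $\St(R)$ contained in $U^\pm$. For an ideal $I$, the \emph{elementary congruence subgroup} $\St(R,I)$ is the normal closure of the root elements $x_\alpha(a)$, $a\in I$. The \emph{full congruence subgroup} $\C(R,I)$ is the preimage of the centre of $\St(R/I)/Z^+Z^-$. It has a description in terms of a highest weight module, given in \S4.

If $R$ is a domain with fraction field $K$, we write $G(K)$ for the simply connected minimal Kac--Moody group. The images of $\St(R)$ and $\St(R,I)$ in $G(K)$ are denoted by $\E(R)$ and $\E(R,I)$. Our principal result reads as follows.

\begin{mtm}
Let $R$ be a commutative ring and let $H$ be a normal subgroup of $\St(R)$. Assume that one of the following holds:
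\begin{enumerate}
\item $\Gamma$ has no triangles;
\item $R$ is a domain and $H$ contains the kernel of $\St(R)\to G(K)$.
\end{enumerate}
Then there is a unique ideal $I$ of $R$ such that
$$\St(R,I)\leq H\leq\C(R,I).$$
\end{mtm}

Case a) applies to every quotient of the Steinberg group, in particular to Tits' simply connected Kac--Moody group over $R$. Case b) describes the normal subgroups of $\E(R)$ for all $\Gamma$. Triangles are special because they lead to the finite root system $\mathsf A_2$, for which $\Kt$ need not be central~\cite{Wen}. Diagrams with multiple bonds are not treated here.

The first consequence is a normal subgroup theorem.

\begin{mcl}\label{nst}
Let $R$ be a domain. A subgroup of $G(K)$ normalised by $\E(R)$ is either central in $G(K)$ or contains $\E(R,I)$ for some ideal $I\neq0$.
\end{mcl}

Thus every non-central normal subgroup of $\E(\ZZ)$ contains $\E(\ZZ,n\ZZ)$ for some $n\geq1$. The same holds for any group between $\E(\ZZ)$ and $G(\QQ)$, such as the stabiliser of the integral lattice in a highest weight module. We can also list the simple quotients.

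\begin{mcl}\label{simple}
Consider the group $\St(R)$, where $\Gamma$ has no triangles, or the group $\E(R)$, where $R$ is a domain. Every proper normal subgroup of this group lies in a maximal one. The maximal normal subgroups are precisely the kernels of the maps onto $G(R/\mathfrak m)/\mathrm{centre}$, where $\mathfrak m$ runs over the maximal ideals of $R$.
\end{mcl}

When $R$ is a field this is simplicity modulo the centre. We claim no novelty for that case, since our concern is with rings.

Our second theorem gives the Kac--Moody counterpart of the theorems of van der Kallen and Lavrenov. Let $\Kt(R)$ be the kernel of the action of $\St(R)$ on the integrable highest weight modules over $R$, and put $\Kt^\pm(R)=\Kt(R)\cap U^\pm$. Here $\Gamma$ may have triangles.

\begin{ctm}
For every commutative ring $R$ the subgroups $\Kt^\pm(R)$ are normal in $\St(R)$, and
$$[\Kt(R),\,\St(R)]\leq\Kt^+(R)\,\Kt^-(R).$$
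For $R=\QQ[\varepsilon]/(\varepsilon^2)$ the group $\Kt(R)$ is not central in $\St(R)$.
\end{ctm}

The groups $\Kt^\pm(R)$ are analogous to the two copies of $\mathrm{NK}_2(R)$ in the classical $\Kt$ of $R[t,t\inv]$. The last assertion shows that $Z^+Z^-$ cannot be dropped from the definition of $\C(R,I)$.

\section{Notations}

All rings are commutative and unital, and $[x,y]=xyx\inv y\inv$.

We fix a finite connected graph $\Gamma$ without loops or multiple edges, with vertex set $S$. We assume that $\Gamma$ is neither a finite nor an affine Dynkin diagram. The root lattice $\Lambda=\bigoplus_{i\in S}\ZZ\alpha_i$ carries the symmetric form with $(\alpha_i,\alpha_i)=2$, $(\alpha_i,\alpha_j)=-1$ for adjacent vertices, and $(\alpha_i,\alpha_j)=0$ otherwise. Let $W$ be the Weyl group, generated by the reflections $s_i$, and let $\Phi$ be the set of real roots. It is a single $W$-orbit. The word \emph{root} always means a real root, and $\hgt\alpha$ is the height of $\alpha$. For $J\subseteq S$ we denote by $\Phi_J$ the root system of the subdiagram $J$.

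Let $\g$ be the derived Kac--Moody algebra over $\QQ$, with Chevalley generators $e_{\pm i}$ and $h_i=[e_i,e_{-i}]$. Choose Chevalley root vectors $e_\alpha$, $\alpha\in\Phi$, with $e_{\pm\alpha_i}=e_{\pm i}$. If $(\alpha,\beta)=-1$, then $[e_\alpha,e_\beta]=N_{\alpha\beta}e_{\alpha+\beta}$ with $N_{\alpha\beta}=\pm1$. Our general references are~\cite{Kac,M2,Tits}.

\begin{df}
The \emph{Steinberg group} $\St(R)$ has generators $x_\alpha(a)$, $\alpha\in\Phi$, $a\in R$, and relations
\begin{align}
&x_\alpha(a)x_\alpha(b)=x_\alpha(a+b),\tag{R1}\\
&[x_\alpha(a),x_\beta(b)]=1&&\text{if }(\alpha,\beta)\geq0,\tag{R2}\\
&[x_\alpha(a),x_\beta(b)]=x_{\alpha+\beta}(N_{\alpha\beta}ab)&&\text{if }(\alpha,\beta)=-1.\tag{R3}
\end{align}
\end{df}

These are Tits' relations for prenilpotent pairs. Nothing is imposed when $(\alpha,\beta)\leq-2$. We abbreviate $x_{\pm\alpha_i}$ to $x_{\pm i}$ and put $w_i=x_i(1)x_{-i}(-1)x_i(1)$. The Chevalley involution of $\g$ induces an automorphism $\omega\colon x_\alpha(a)\mapsto x_{-\alpha}(\pm a)$ of $\St(R)$.

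For $J\subseteq S$ let $\St_J$, $U_J^+$ and $U_J^-$ be the subgroups generated by the $x_\alpha(R)$ with $\alpha\in\Phi_J$ arbitrary, positive and negative, respectively. Thus $U^\pm=U_S^\pm$. The first two lemmas are well known, and we include their short proofs.

\begin{lm}\label{sum}
Every non-simple positive root of $\Phi_J$ is a sum of two positive roots $\beta_1,\beta_2\in\Phi_J$ with $(\beta_1,\beta_2)=-1$. Hence $U_J^\pm$ is generated by the subgroups $x_{\pm j}(R)$, $j\in J$.
\end{lm}

\begin{proof}
Write the root as $\beta=w\alpha_j$, where $j\in J$, $w$ lies in the Weyl group of $J$, and $\ell(w)$ is as small as possible. Let $w=w's_k$ with $\ell(w')<\ell(w)$, so that $w'\alpha_k>0$. Then $k\neq j$, since $\beta>0$, and $k$ is adjacent to $j$ by minimality. Therefore $\beta=w'\alpha_j+w'\alpha_k$. If $w'\alpha_j<0$, then $w'=w''s_j$ with $\ell(w'')<\ell(w')$, and $\beta=w''\alpha_k$, which contradicts minimality. The second assertion follows from R3 by induction on the height.
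\end{proof}

\begin{lm}\label{level}
One has $w_ix_\beta(a)w_i\inv=x_{s_i\beta}(\pm a)$. For a normal subgroup $H$ of $\St(R)$, the set $\{a\in R\mid x_\beta(a)\in H\}$ is an ideal which does not depend on $\beta$.
\end{lm}

\begin{proof}
For $\beta=\pm\alpha_j$ the formula holds already in a Steinberg group of type $\mathsf A_2$ or $\mathsf A_1\times\mathsf A_1$. The general case follows from Lemma~\ref{sum} and R3 by induction on $|\hgt\beta|$. So the set in question is an additive subgroup independent of $\beta$. It is an ideal by R3.
\end{proof}

This ideal is called the \emph{level} of $H$. The presentation shows that $\St(R,I)$ is the kernel of $\St(R)\to\St(R/I)$.

For a dominant integral weight $\lambda$, let $L(\lambda)_\ZZ$ be the lattice in the irreducible highest weight module obtained by applying the divided powers of the $e_{-i}$ to a highest weight vector. The group $\St(R)$ acts on $L(\lambda)_R=L(\lambda)_\ZZ\otimes R$ by $x_\alpha(a)=\sum_na^ne_\alpha^n/n!$. By definition $\Kt(R)$ is the kernel of the action on all these modules. We write $L_R=L(\rho)_R$, where $\rho(h_i)=1$ for all $i$, and we denote its highest weight vector by $v$. Weights are written as $\rho-\sum n_i\alpha_i$, so that $L_R$ is graded by $\rho+\Lambda$. Note that $w_iv=\pm e_{-i}v$.

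The graph $\Gamma$ contains an induced subgraph which is an affine Dynkin diagram. Indeed, one can take a shortest cycle, or, if $\Gamma$ is a tree, a subtree of type $\widetilde{\mathsf D}$ or $\widetilde{\mathsf E}$. We fix such a subgraph $\Theta$. Since $\Theta\neq S$, some vertex outside $\Theta$ is adjacent to $\Theta$.

Let $0\in\Theta$ be the extending vertex, $\Psi=\Phi_{\Theta\setminus\{0\}}$ the corresponding finite root system, and $\delta$ the null root. Then $\Phi_\Theta=\Psi+\ZZ\delta$. The rank of $\Psi$ is at least $2$, and it is at least $3$ unless $\Theta$ is a triangle. Put $B=R[t,t\inv]$ and let $\St(\Psi,B)$ be the usual Steinberg group. The loop realisation of the affine algebra gives a homomorphism
$$\iota\colon\St(\Psi,B)\to\St(R),\qquad x_\gamma(at^n)\mapsto x_{\gamma+n\delta}(\pm a).$$
It respects the relations because $(\gamma+n\delta,\gamma'+n'\delta)=(\gamma,\gamma')$.

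Let $\Kt(\Psi,B)$ be the kernel of the projection of $\St(\Psi,B)$ onto the elementary subgroup $\E(\Psi,B)$ of the simply connected Chevalley group. We use two published theorems, valid for every commutative ring $B$.

\begin{description}
\item[(A)] If $\Psi$ has rank at least $3$, then $\Kt(\Psi,B)$ is central in $\St(\Psi,B)$. See~\cite{vdK} for type $\mathsf A$, \cite{LS} for type $\mathsf D$ and~\cite{Sin} for type $\mathsf E$.
\item[(B)] For every normal subgroup $N$ of $\E(\Psi,B)$ there is an ideal $\mathfrak a$ of $B$ such that $N$ contains all $x_\gamma(\mathfrak a)$ and acts trivially on the Chevalley Lie algebra over $B/\mathfrak a$. See~\cite{Wil,Gol,Vas}.
\end{description}

For a field $K$, the group $G(K)$ is a quotient of $\St(K)$. It acts on $L_K$, and $\omega$ descends to it. We use the following standard facts~\cite[Ch.~7 and App.~B]{M2}.

\begin{description}
\item[(C)] The group $G(K)$ has a Bruhat decomposition. The intersection of all conjugates of its Borel subgroup is the centre, which meets the unipotent subgroups trivially.
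\item[(D)] The simply connected Kac--Moody group of type $\Theta$ over $K$ is a central extension of the Chevalley group of type $\Psi$ over $K[t,t\inv]$.
\end{description}

The proof is organised as follows. In \S2 we introduce coordinates $c_i$ on $U^+$ and control the conjugates of root elements of large height (Lemma~\ref{deep}). This yields a centrality criterion (Lemma~\ref{criterion}): a normal subgroup is central modulo $Z^+Z^-$ as soon as its unipotent elements have zero coordinates. In \S3 we show that these coordinates always lie in the level of the subgroup (Lemma~\ref{extraction}). In \S4 we pass to the quotient by the level and obtain the Main Theorem. The corollaries are proved in \S5 and the Centrality Theorem in \S6.

\section{Conjugates of root elements of large height}

\begin{df}
For $i\in J\subseteq S$, let $U_{J,i}$ be the subgroup generated by the $x_j(R)$ with $j\in J\setminus\{i\}$ and by the $x_{\alpha_i+\alpha_j}(R)$ with $j\in J$ adjacent to $i$. For $u\in U^+$ define the \emph{coordinate} $c_i(u)\in R$ by
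$$u\,e_{-i}v=e_{-i}v+c_i(u)\,v.$$
\end{df}

Since $U^+$ fixes $v$, the map $c_i\colon U^+\to R$ is a homomorphism. It sends $x_i(a)$ to $a$ and kills $x_j(a)$ for $j\neq i$.

\begin{lm}\label{levi}
The group $U_{J,i}$ is normalised by $x_i(R)$ and by $x_{-i}(R)$. It is the kernel of $c_i$ on $U_J^+$.
\end{lm}

\begin{proof}
Each root $\beta$ in the definition of $U_{J,i}$ satisfies $|(\beta,\alpha_i)|\leq1$, and this set of roots is stable under $s_i$. So the first assertion follows from R2 and R3. By Lemma~\ref{sum} we get $U_J^+=U_{J,i}\,x_i(R)$. The coordinate $c_i$ vanishes on the first factor and is injective on the second.
\end{proof}

The next lemma takes the place of the conjugation formula in~\cite{Lav}. Over a field it reflects the familiar fact that root subgroups of large height fix large balls in the building~\cite{CR}. We need it inside the Steinberg group.

\begin{lm}\label{deep}
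For every $g\in\St_J$ there is an integer $N>0$ with the following property. For all $\beta\in\Phi_J$ and $a\in R$,
$$g\,x_\beta(a)\,g\inv\in U_J^+\ \text{ if }\hgt\beta\geq N,\qquad g\,x_\beta(a)\,g\inv\in U_J^-\ \text{ if }\hgt\beta\leq-N.$$
\end{lm}

\begin{proof}
Using $\omega$, we only need to consider positive roots. By Lemma~\ref{sum} we can write $g=g_m\cdots g_1$ with $g_k\in x_{\pm i_k}(R)$ and $i_k\in J$. Any given vector of $L_R$ is fixed by $x_\beta(R)$ once $\hgt\beta$ is large enough, because the weights of $L_R$ are bounded above. Choose $N$ so that for $\hgt\beta\geq N$ the group $x_\beta(R)$ fixes the $m$ vectors
$$(g_{k-1}\cdots g_1)\inv e_{-i_k}v,\qquad1\leq k\leq m.$$
Put $y_0=x_\beta(a)$ and $y_k=g_ky_{k-1}g_k\inv$. Then $y_{k-1}$ fixes $e_{-i_k}v$. If $y_{k-1}\in U_J^+$, this means that $c_{i_k}(y_{k-1})=0$. By Lemma~\ref{levi} both $y_{k-1}$ and $y_k$ then lie in $U_{J,i_k}$. By induction $y_m\in U_J^+$.
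\end{proof}

\begin{lm}\label{criterion}
Let $H$ be a normal subgroup of $\St(R)$. Assume that all $c_i$ vanish on $H\cap U^+$ and on $\omega(H)\cap U^+$. Then the subgroups $H^\pm=H\cap U^\pm$ are normal in $\St(R)$, and
$$[H,\,\St(R)]\leq H^+H^-\leq Z^+Z^-.$$
\end{lm}

\begin{proof}
By Lemma~\ref{levi}, for every $i$ the group $H^+$ equals $H\cap U_{S,i}$ and is normalised by $x_{\pm i}(R)$. So $H^+$ is normal. The same applies to $\omega(H^-)=\omega(H)\cap U^+$. In particular $H^\pm\leq Z^\pm$.

Choose $\alpha,\beta\in\Phi_\Theta$ with $(\alpha,\beta)=1$. For every $n$ the roots $\beta+n\delta$ and $\alpha-\beta-n\delta$ have product $-1$, so that
$$x_\alpha(a)=[x_{\beta+n\delta}(\pm a),\,x_{\alpha-\beta-n\delta}(1)].$$
Let $g\in H$ and take $n$ large. By Lemma~\ref{deep},
$$[g,\,x_{\beta+n\delta}(\pm a)]\in H^+,\qquad[g,\,x_{\alpha-\beta-n\delta}(1)]\in H^-.$$
Hence $g$ commutes with $x_\alpha(a)$ modulo $H^+H^-$. So the centraliser of $H/H^+H^-$ in $\St(R)/H^+H^-$ contains $x_\alpha(R)$. This centraliser is normal, and by Lemma~\ref{level} it is the whole group.
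\end{proof}

\section{Extraction of root elements}

Throughout this section $H$ is a normal subgroup of $\St(R)$ of level $I$. Our aim is to prove that $c_i(H\cap U^+)\subseteq I$. First we show that it suffices to do this for one vertex.

\begin{lm}\label{transfer}
The additive group $c_i(H\cap U^+)$ does not depend on $i$.
\end{lm}

\begin{proof}
Let $i$ and $j$ be adjacent and let $u\in H\cap U^+$. The commutator $[u,x_j(1)]$ lies in $H\cap U^+$ and has zero coordinates. By Lemma~\ref{levi},
$$u'=w_i\,[u,x_j(1)]\,w_i\inv\in H\cap U^+.$$

Let $L'\subseteq L_R$ be the sum of the weight spaces with weights $\rho-m\alpha_i-n\alpha_j$. It is stable under $x_{\pm i}(R)$ and $x_{\pm j}(R)$, and $x_k(R)$ acts trivially on it for $k\neq i,j$. So $u$ acts on $L'$ as a product $u_0$ of elements of $x_i(R)$ and $x_j(R)$, with $c_i(u_0)=c_i(u)$. By R2 and R3,
$$[u_0,x_j(1)]=x_{\alpha_i+\alpha_j}(\pm c_i(u)).$$
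Therefore $u'$ acts on $L'$ as $x_j(\pm c_i(u))$. As $e_{-j}v\in L'$, we get $c_j(u')=\pm c_i(u)$. It remains to recall that $\Gamma$ is connected.
\end{proof}

The following lemma moves the problem into the affine subgroup.

\begin{lm}\label{erase}
Write $u\in U^+$ as a word in the elements $x_i(a)$, $i\in S$. Let $l\in U_\Theta^+$ be the word obtained by deleting all letters with $i\notin\Theta$. Then for all $\gamma\in\Psi$, $b\in R$ and all sufficiently large $n$,
$$[u,\,x_{\gamma-n\delta}(b)]=[l,\,x_{\gamma-n\delta}(b)].$$
\end{lm}

\begin{proof}
We have $u=pl$, where $p$ is a finite product of elements $g\,x_k(a)\,g\inv$ with $g\in U_\Theta^+$ and $k\notin\Theta$. For such $k$ the group $x_k(R)$ centralises $U_\Theta^-$, by R2. Put $y=l\,x_{\gamma-n\delta}(b)\,l\inv$. If $n$ is large, then Lemma~\ref{deep} for $J=\Theta$ shows that $g\inv yg\in U_\Theta^-$ for each of the finitely many elements $g$ above. Hence $y$ commutes with $p$, and $u\,x_{\gamma-n\delta}(b)\,u\inv=y$.
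\end{proof}

Put $H_0=\iota\inv(H)$. As in Lemma~\ref{level}, the set of $f\in B$ with $x_\gamma(f)\in H_0$ is an ideal of $B$ independent of $\gamma\in\Psi$. We call it the level of $H_0$. The affine group has normal subgroups of every level in $B$. A vertex outside $\Theta$ rules out all but the extended ideals.

\begin{lm}\label{coefficients}
The level of $H_0$ is $I[t,t\inv]$.
\end{lm}

\begin{proof}
Clearly the level contains $I[t,t\inv]$. Choose adjacent vertices $j\in\Theta$ and $k\notin\Theta$, and write $\alpha_j=\gamma+n\delta$ with $\gamma\in\Psi$. Let $f\neq0$ lie in the level of $H_0$. After multiplying $f$ by a power of $t$, we may assume that its highest term is $at^n$. Then
$$\iota(x_\gamma(f))=x_j(\pm a)\,y,$$
where $y$ is a product of root elements with roots $\alpha_j-m\delta$, $m\geq1$. These roots are negative, so $y\in U_\Theta^-$ commutes with $x_k(1)$. Therefore $H$ contains
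$$[\iota(x_\gamma(f)),\,x_k(1)]=x_{\alpha_j+\alpha_k}(\pm a).$$
Thus $a\in I$. Now $f-at^n$ also lies in the level of $H_0$, and we conclude by induction on the number of terms.
\end{proof}

\begin{lm}\label{extraction}
Assume that $H$ satisfies condition {\rm a)} or {\rm b)} of the Main Theorem. Then $c_i(H\cap U^+)\subseteq I$ for all $i\in S$.
\end{lm}

\begin{proof}
First observe that
\begin{equation}\label{central}
[\Kt(\Psi,B),\,\St(\Psi,B)]\leq H_0.
\end{equation}
In case a) the left hand side is trivial by (A). In case b) its image in $G(K)$ is trivial by (D).

Apply (B) to the image of $H_0$ in $\E(\Psi,B)$, and let $\mathfrak a$ be the resulting ideal. For $f\in\mathfrak a$ and $\gamma\in\Psi$ we have $x_\gamma(f)\in H_0\,\Kt(\Psi,B)$. By~\eqref{central}, the element $x_\gamma(f)$ is central modulo $H_0$. Taking its commutator with $x_{\gamma'}(1)$, where $(\gamma,\gamma')=-1$, we see that $f$ lies in the level of $H_0$. So $\mathfrak a\subseteq I[t,t\inv]$ by Lemma~\ref{coefficients}. Consequently $H_0$ acts trivially on the Chevalley Lie algebra of type $\Psi$ over $(R/I)[t,t\inv]$.

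Let $u\in H\cap U^+$ and define $l$ as in Lemma~\ref{erase}. Lift the word $l$ letter by letter to $\tilde l\in\St(\Psi,B)$. The letter $x_0(a)$ lifts to $x_{-\theta}(\pm at)$, where $\theta$ is the highest root of $\Psi$, and the other letters do not involve $t$. Let $g$ be the matrix by which $\tilde l$ acts on the Chevalley Lie algebra modulo $I$. Its entries lie in $(R/I)[t]$.

Choose adjacent vertices $i,j\in\Theta\setminus\{0\}$. By Lemma~\ref{erase}, $[\tilde l,\,x_{\alpha_j}(t^{-n})]\in H_0$ for all large $n$. The element $x_{\alpha_j}(s)$ acts as $1+sX+s^2Y$, where $X=\ad e_j$ and $Y$ is an integral matrix. Hence
$$(gX-Xg)+t^{-n}(gY-Yg)=0\qquad\text{for all large }n.$$
Subtract two consecutive equations. Since $t-1$ is not a zero divisor, we get $gY=Yg$, and then $gX=Xg$. In other words, $\ad(ge_j-e_j)=0$.

Now put $t=0$. The matrix $g(0)$ is the product of the letters of $l$ with indices in $\Theta\setminus\{0\}$. So $g(0)e_j-e_j$ is a linear combination of positive root vectors, in which $e_{\alpha_i+\alpha_j}$ has coefficient $\pm c_i(u)$ modulo $I$. In its bracket with $e_{-i}$, the vector $e_j$ therefore has coefficient $\pm c_i(u)$. This bracket is zero, so $c_i(u)\in I$. Lemma~\ref{transfer} extends the conclusion to all vertices.
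\end{proof}

\begin{rk}
Condition a) was used only to ensure that $\Theta$ is not a triangle. So in the Main Theorem it may be replaced by the assumption that $\Gamma$ has at least one induced affine subdiagram other than a triangle.
\end{rk}

\section{Proof of the Main Theorem}

To prove uniqueness of the ideal we need a module on which $Z^\pm$ act trivially.

\begin{df}
Let $M\subseteq L_R$ be the $R$-span of the orbit $\St(R)v$. Let $M^0$ consist of all $m\in M$ such that the coefficient of $v$ in $gm$ is zero for every $g\in\St(R)$. Put $\overline L_R=M/M^0$.
\end{df}

\begin{lm}\label{reduced}
The groups $Z^\pm$ act trivially on $\overline L_R$. If the action of $x_\alpha(a)$ on $\overline L_R$ commutes with that of $\St(R)$, then $a=0$.
\end{lm}

\begin{proof}
Let $g\in\St(R)$. For $z\in Z^+$ we have $zgv=g(g\inv zg)v=gv$. For $z\in Z^-$ the element $gzg\inv$ lies in $U^-$, so it does not change the coefficient of $v$ in any vector. Hence $zm-m\in M^0$ for all $m\in M$.

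If $x_\alpha(a)$ acts centrally, then by R3 and Lemma~\ref{level} the element $x_i(a)$ acts trivially. So $x_i(a)w_iv-w_iv=\pm av$ lies in $M^0$, and $a=0$.
\end{proof}

It follows that $\C(R,I)$ acts centrally on $\overline L_{R/I}$, and that its level is exactly $I$.

\begin{proof}[Proof of the Main Theorem]
Let $I$ be the level of $H$, so that $\St(R,I)\leq H$. The subgroup $\omega(H)$ has the same level and also satisfies a) or b). By Lemma~\ref{extraction}, all coordinates of the elements of $H\cap U^+$ and of $\omega(H)\cap U^+$ lie in $I$.

Let $\overline H$ be the image of $H$ in $\St(R/I)$. Then $H$ is the full preimage of $\overline H$, and the group $U^+$ over $R$ maps onto the group $U^+$ over $R/I$. So every element of $\overline H\cap U^+$ lifts to $H\cap U^+$ and has zero coordinates. The same holds for $\omega(\overline H)$. By Lemma~\ref{criterion}, applied over $R/I$, the group $\overline H$ is central modulo $Z^+Z^-$. This means that $H\leq\C(R,I)$.

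Finally, if $\St(R,I')\leq H\leq\C(R,I')$, then the level of $H$ is $I'$, since both outer groups have level $I'$. Thus $I'=I$.
\end{proof}

\begin{rk}
Suppose that $\Gamma$ has no triangles. Then $\C(R,I)$ is exactly the group of elements acting centrally on $\overline L_{R/I}$. Indeed, the latter group is normal and has level $I$ by Lemma~\ref{reduced}, so the Main Theorem applies to it. If $R/I$ is a $\QQ$-algebra, then $\overline L_{R/I}=L_{R/I}$, because $L_\QQ$ is irreducible.
\end{rk}

\section{Kac--Moody groups over domains}

In this section we prove the two corollaries. In the next two lemmas $R$ is a domain with fraction field $K$.

\begin{lm}\label{radical}
The kernel of the action of $G(K)$ on $L_K$ is central. The subgroups $Z^\pm$ of $\St(R)$ have trivial image in $G(K)$.
\end{lm}

\begin{proof}
As $\rho$ is regular, the Bruhat decomposition shows that the stabiliser of $v$ lies in the Borel subgroup. By (C), an element which fixes the whole orbit $G(K)v$ is central. This proves the first assertion.

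The group $Z^+$ fixes the $K$-span of $\E(R)v$ pointwise. We claim that this span is stable under $G(K)$. If $R$ is finite, then $\E(R)=G(K)$. If $R$ is infinite, then a subspace stable under $x_{\pm i}(R)$ is stable under all divided powers of $e_{\pm i}$, by the Vandermonde determinant. So the image of $Z^+$ is central and unipotent, hence trivial. For $Z^-$ apply $\omega$.
\end{proof}

For $c\in R\setminus\{0\}$ let $F_c\leq\E(R)$ be generated by all $x_{\pm j}(cR)$, $j\in S$. By R3 it contains $x_{\pm(\alpha_i+\alpha_j)}(c^2R)$ for adjacent $i$ and $j$. The next lemma is the usual clearing of denominators, as in~\cite{Sus}.

\begin{lm}\label{denominators}
For $g\in G(K)$ and $c\neq0$ there is $c'\neq0$ such that $gF_{c'}g\inv\leq F_c$.
\end{lm}

\begin{proof}
By induction on the length of $g$ and by symmetry, we may assume that $g=x_i(r/s)$ with $r,s\in R$. Put $d=sc^2$. By R2 and R3, conjugation by $g$ sends the following groups into $F_c$: the group $x_i(dR)$, the groups $x_{\pm j}(dR)$ for $j\neq i$, and the groups $x_{-\alpha_i-\alpha_j}(dR)$ for $j$ adjacent to $i$. For such an adjacent $j$ we have
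$$x_{-i}(d^2a)=[x_{-\alpha_i-\alpha_j}(\pm da),\,x_j(d)].$$
So we can take $c'=d^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{nst}]
Let $N\leq G(K)$ be normalised by $\E(R)$. Let $H$ be the preimage of $N\cap\E(R)$ in $\St(R)$, and let $I$ be its level. If $I\neq0$, we are done. Otherwise $H\leq\C(R,0)$ by the Main Theorem, and $N\cap\E(R)$ is central in $\E(R)$ by Lemma~\ref{radical}. This settles the case $R=K$, so we may assume that $R$ is infinite.

Let $g\in N$. Choose $c\neq0$ with $gF_cg\inv\leq\E(R)$. Then $[g,F_c]\leq N\cap\E(R)$ is central in $\E(R)$, so $x\mapsto[g,x]$ is a homomorphism from $F_c$ to an abelian group. Hence $g$ centralises $[F_c,F_c]$, which contains all $x_{\pm j}(c^3R)$ by R3. Since $c^3R$ is infinite, $g$ commutes on $L_K$ with all $x_{\pm j}(K)$. By Lemma~\ref{radical}, $[g,G(K)]$ is central. Thus $x\mapsto[g,x]$ is a homomorphism from the perfect group $G(K)$ to an abelian group, and $g$ is central.
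\end{proof}

\begin{proof}[Proof of Corollary~\ref{simple}]
Let $k$ be a field and let $N$ be the kernel of $\St(k)\to G(k)/\mathrm{centre}$. By Lemma~\ref{radical}, $\C(k,0)\leq N$. A proper normal subgroup of $\St(k)$ containing $N$ has level $0$ and satisfies b), so it lies in $\C(k,0)$. Hence $N=\C(k,0)$ and $G(k)/\mathrm{centre}$ is simple. Therefore $\C(R,\mathfrak m)$ is a maximal normal subgroup of $\St(R)$, with quotient $G(R/\mathfrak m)/\mathrm{centre}$.

Now let $H$ be a proper normal subgroup of $\St(R)$ satisfying a) or b). Its level $I$ is a proper ideal, and for every maximal ideal $\mathfrak m\supseteq I$ we have
$$H\leq\C(R,I)\leq\C(R,\mathfrak m).$$
The second inclusion holds because a surjection of rings maps $Z^\pm$ into $Z^\pm$. This proves the corollary for $\St(R)$. If $R$ is a domain, the kernel of $\St(R)\to\E(R)$ has level $0$ and satisfies b). So it lies in every $\C(R,\mathfrak m)$, and the statement descends to $\E(R)$.
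\end{proof}

\section{The Kac--Moody $\Kt$}

The positive part of the Centrality Theorem needs only the results of \S2.

\begin{lm}\label{ktwo}
The subgroups $\Kt^\pm(R)$ are normal, and
$$[\Kt(R),\St(R)]\leq\Kt^+(R)\,\Kt^-(R).$$
\end{lm}

\begin{proof}
Let $u\in U^+$. If $u\in\Kt(R)$, then $u$ fixes $e_{-i}v$, so $c_i(u)=0$. If $\omega(u)\in\Kt(R)$, then $\omega(u)$ fixes $v$. The coefficient of $e_{-i}v$ in $\omega(u)v$ is $\pm c_i(u)$, so again $c_i(u)=0$. Now apply Lemma~\ref{criterion}.
\end{proof}

For the counterexample we use the vertex algebra $V$ of the even lattice $\Lambda$ over $\QQ$; see~\cite{Bor} and~\cite[\S5.4]{Kac2}. It is graded by $\Lambda$ and by conformal weight. Let $V_1$ be its subspace of conformal weight one. We need the following standard facts.

The space $V_1$ is an integrable $\g$-module, and $h_i$ acts on its component of degree $\mu$ by $(\alpha_i,\mu)$. For $\alpha\in\Phi$, the vector $e_\alpha$ acts as the zero mode of a non-zero multiple $\tilde e_\alpha$ of $e^\alpha\in V_1$. These vectors satisfy
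$$e_\alpha\cdot\tilde e_\beta=\begin{cases}0&\text{if }(\alpha,\beta)\geq0,\\ N_{\alpha\beta}\,\tilde e_{\alpha+\beta}&\text{if }(\alpha,\beta)=-1,\\ \text{a non-zero multiple of }\alpha(-1)e^{\alpha+\beta}&\text{if }(\alpha,\beta)=-2.\end{cases}$$
For fixed $\mu$, the map $\nu\mapsto\nu(-1)e^\mu$ from $\Lambda\otimes\QQ$ to $V$ is linear and injective.

Put $m_\alpha=(\tilde e_\alpha,e_\alpha)\in V_1\oplus\g$. Let $P$ be the $\g$-submodule generated by all $m_\alpha$. It is integrable, so $\St(\QQ)$ acts on it. In the rest of this section $R=\QQ[\varepsilon]/(\varepsilon^2)$.

\begin{lm}\label{semidirect}
There is a surjective homomorphism
$$\psi\colon\St(R)\to P\rtimes\St(\QQ),\qquad x_\alpha(a+b\varepsilon)\mapsto(bm_\alpha,\,x_\alpha(a)).$$
If $\psi(z)=(m,1)$ and the $\g$-component of $m$ is zero, then $z\in\Kt(R)$.
\end{lm}

\begin{proof}
Each defining relation involves roots $\alpha$ and $\beta$ with $(\alpha,\beta)\geq-1$. Let $\mathfrak n$ be the nilpotent Lie algebra generated by $e_\alpha$ and $e_\beta$. By the first two formulae above, $e_\gamma\mapsto m_\gamma$ is a map of $\mathfrak n$-modules $\mathfrak n\to P$. It induces a homomorphism
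$$\exp(\mathfrak n\otimes R)=\mathfrak n\rtimes\exp\mathfrak n\to P\rtimes\St(\QQ).$$
The relation holds in $\exp(\mathfrak n\otimes R)$, so $\psi$ is well defined.

The image of $\psi$ contains $\St(\QQ)$ and the $\QQ$-span of the $\St(\QQ)$-orbits of the $m_\alpha$. This span is a $\g$-submodule, hence equals $P$.

Finally, $x_\alpha(a+b\varepsilon)$ acts on $L(\lambda)_R$ as $(1+\varepsilon be_\alpha)x_\alpha(a)$. So the action of $\St(R)$ factors through the composite of $\psi$ with the projection onto $\g\rtimes\St(\QQ)$.
\end{proof}

\begin{lm}\label{noncentral}
The group $\Kt(R)$ is not central in $\St(R)$.
\end{lm}

\begin{proof}
Take $\alpha\in\Psi$. In the loop realisation of the affine subalgebra we have $[e_\alpha\otimes t,\,e_{-\alpha}]=[e_\alpha,\,e_{-\alpha}\otimes t]$. So for a suitable choice of sign the element
$$m=e_{\alpha+\delta}\cdot m_{-\alpha}\pm e_\alpha\cdot m_{\delta-\alpha}\in P$$
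has zero $\g$-component. Its $V_1$-component is
$$c\,(\alpha+\delta)(-1)e^\delta+c'\,\alpha(-1)e^\delta\qquad\text{with }c,c'\neq0.$$
This is non-zero, because $\alpha$ and $\delta$ are linearly independent. By Lemma~\ref{semidirect} there is $z\in\Kt(R)$ with $\psi(z)=(m,1)$.

If $z$ were central, then $m$ would be fixed by $\St(\QQ)$, and hence annihilated by $\g$. But for a vertex $k\notin\Theta$ adjacent to $\Theta$ we have $h_k\cdot m=(\alpha_k,\delta)\,m\neq0$.
\end{proof}

Lemmas~\ref{ktwo} and~\ref{noncentral} together prove the Centrality Theorem.

\begin{thebibliography}{99}

\bibitem{Abe} E.~Abe, \emph{Normal subgroups of Chevalley groups over commutative rings}, Contemp. Math. \textbf{83} (1989), 1--17.

\bibitem{ACLM} A.~Ali, L.~Carbone, D.~Liu, S.~H.~Murray, \emph{Strong integrality of inversion subgroups of Kac--Moody groups}, J. Lie Theory \textbf{34} (2024), 453--468.

\bibitem{All} D.~Allcock, \emph{Steinberg groups as amalgams}, Algebra Number Theory \textbf{10} (2016), 1791--1843.

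\bibitem{AC} D.~Allcock, L.~Carbone, \emph{Presentation of hyperbolic Kac--Moody groups over rings}, J. Algebra \textbf{445} (2016), 232--243.

\bibitem{Bass} H.~Bass, \emph{K-theory and stable algebra}, Publ. Math. IH\'ES \textbf{22} (1964), 5--60.

\bibitem{Bor} R.~E.~Borcherds, \emph{Vertex algebras, Kac--Moody algebras, and the Monster}, Proc. Nat. Acad. Sci. USA \textbf{83} (1986), 3068--3071.

\bibitem{CR} P.-E.~Caprace, B.~R\'emy, \emph{Simplicity and superrigidity of twin building lattices}, Invent. Math. \textbf{176} (2009), 169--221.

\bibitem{Cor} R.~Corveleyn, \emph{Presentation of Borel subgroups of Kac--Moody groups over local rings}, arXiv:2610.05224.

\bibitem{FHK} A.~Farahmand Parsa, M.~Horn, R.~K\"ohl, \emph{Isomorphisms and rigidity of arithmetic Kac--Moody groups}, J. Lie Theory \textbf{26} (2016), 1079--1105.

\bibitem{Gol} I.~Z.~Golubchik, \emph{On the general linear group over an associative ring}, Uspekhi Mat. Nauk \textbf{28} (1973), no.~3, 179--180.

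\bibitem{Kac} V.~G.~Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed., Cambridge Univ. Press, 1990.

\bibitem{Kac2} V.~G.~Kac, \emph{Vertex algebras for beginners}, 2nd ed., Amer. Math. Soc., 1998.

\bibitem{vdK} W.~van der Kallen, \emph{Another presentation for Steinberg groups}, Indag. Math. \textbf{39} (1977), 304--312.

\bibitem{Lav} A.~Lavrenov, \emph{Another presentation for symplectic Steinberg groups}, J. Pure Appl. Algebra \textbf{219} (2015), 3755--3780.

\bibitem{LS} A.~Lavrenov, S.~Sinchuk, \emph{On centrality of even orthogonal $\Kt$}, J. Pure Appl. Algebra \textbf{221} (2017), 1134--1145.

\bibitem{Mar} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{M1} T.~Marquis, \emph{Abstract simplicity of locally compact Kac--Moody groups}, Compos. Math. \textbf{150} (2014), 713--728.

\bibitem{M2} T.~Marquis, \emph{An introduction to Kac--Moody groups over fields}, European Math. Soc., 2018.

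\bibitem{MM} T.~Marquis, B.~M\"uhlherr, \emph{Presentation and uniqueness of Kac--Moody groups over local rings}, arXiv:2510.11272.

\bibitem{Sin} S.~Sinchuk, \emph{On centrality of $\Kt$ for Chevalley groups of type $\mathsf E_\ell$}, J. Pure Appl. Algebra \textbf{220} (2016), 857--875.

\bibitem{SV} A.~Stepanov, N.~Vavilov, \emph{Decomposition of transvections: a theme with variations}, K-Theory \textbf{19} (2000), 109--153.

\bibitem{Sus} A.~A.~Suslin, \emph{On the structure of the special linear group over polynomial rings}, Math. USSR Izv. \textbf{11} (1977), 221--238.

\bibitem{Tits} J.~Tits, \emph{Uniqueness and presentation of Kac--Moody groups over fields}, J. Algebra \textbf{105} (1987), 542--573.

\bibitem{Vas} L.~N.~Vaserstein, \emph{On normal subgroups of Chevalley groups over commutative rings}, T\^ohoku Math. J. \textbf{38} (1986), 219--230.

\bibitem{Wen} M.~Wendt, \emph{On homotopy invariance for homology of rank two groups}, J. Pure Appl. Algebra \textbf{216} (2012), 2291--2301.

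\bibitem{Wil} J.~S.~Wilson, \emph{The normal and subnormal structure of general linear groups}, Proc. Cambridge Philos. Soc. \textbf{71} (1972), 163--177.

\end{thebibliography}

\end{document}
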